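\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Hilbert complexes, K\"ahler potentials and the $L^2$-cohomology of the Bergman metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Donnelly and Fefferman proved that the Bergman metric of a strongly pseudoconvex domain in $\C^n$ has no $L^2$-cohomology outside the middle degree. We determine what remains of this theorem without strong pseudoconvexity.
\begin{enumerate}
\item On every bounded pseudoconvex domain with Lipschitz boundary the reduced $L^2$-cohomology vanishes in all degrees different from $n$. More precisely, the Donnelly--Fefferman estimate holds with the loss of one logarithm of the distance to the boundary.
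\item This loss is optimal. For each $n\geq4$ there is a pseudoconvex domain with real analytic boundary whose unreduced $L^2$-cohomology is infinite dimensional in degree $2n-3$.
\end{enumerate}
The first result rests on a Hardy inequality which requires no bound on the gradient of the K\"ahler potential. The second comes from a scaling limit whose Bergman metric is incomplete and on which minimal and maximal $L^2$-cohomology have a non-zero common part.
\end{abstract}

\section*{Introduction}

An open riemannian manifold $(M,g)$ has several $L^2$-cohomology theories. One can use the minimal or the maximal extension of $d$, and one can divide by the range of $d$ or by its closure. Bei \cite{Be} studied the groups
$$\overline H^k_{2,m\to M}(M,g)=\im\big(\overline H^k_{2,min}(M,g)\to\overline H^k_{2,max}(M,g)\big).$$
He showed that the wedge product pairs them non-degenerately and that they bound from below the reduced cohomology of every closed extension of the de Rham complex. Extending a result of Anderson \cite{An}, he also showed that they contain a copy of $\im(H^k_c(M)\to H^k(M))$. For a metric of geometric origin one then wants to know whether anything beyond this topological part is present, and whether the reduced and unreduced theories agree.

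A classical test case is the Bergman metric of a bounded pseudoconvex domain $\Omega\subset\C^n$. Since $\Omega$ is Stein, the topological part vanishes for $k\neq n$. For smooth \emph{strongly} pseudoconvex domains, Donnelly and Fefferman \cite{DF} proved that the $L^2$-cohomology vanishes in these degrees too, and that the Laplacian is bounded below there by a positive constant. This leads to the question:
\begin{itemize}
\item does the Donnelly--Fefferman theorem hold on weakly pseudoconvex domains, in its reduced or in its unreduced form?
\end{itemize}

Donnelly \cite{Do1,Do2} gave a positive answer for domains of finite type in $\C^2$, for locally convexifiable domains of finite type and for homogeneous domains. McNeal \cite{Mc} treated further domains of finite type, and Yeung \cite{Ye} the uniformly squeezing domains. These proofs control the size of a primitive of the K\"ahler form. By Gromov \cite{Gr} a bounded primitive gives a spectral gap (see \cite{CCL} for recent work on the constant). By Jost--Zuo \cite{JZ} and Cao--Xavier \cite{CX} a primitive of linear growth gives reduced vanishing; see also \cite{Hi,Mc}. To our knowledge the question has remained open even for real analytic boundaries. We answer both parts of it.

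Let $\delta$ be the euclidean distance to $\partial\Omega$, and put
$$\ell=2+\log(\operatorname{diam}\Omega/\delta),\qquad \E(u)=\|du\|^2+\|d^*u\|^2 .$$
Norms, adjoints and volumes are those of the Bergman metric.

\begin{teo}\label{main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with Lipschitz boundary. There is a constant $C$ such that, for $k\neq n$, every $k$-form $u\in\mathcal D(d)\cap\mathcal D(d^*)$ satisfies
\begin{equation}\label{hardy}
\int_\Omega\frac{|u|^2}{\ell}\,dV\leq C\,\E(u).
\end{equation}
Consequently:
\begin{enumerate}
\item The space of $L^2$ harmonic $k$-forms is zero for $k\neq n$. It is infinite dimensional for $k=n$.
\item If $v$ is a closed $k$-form, $k\neq n$, with $\int\ell|v|^2dV<\infty$, then $v=du$ with $\|u\|^2\leq C\int\ell|v|^2dV$. The same holds for $\bar\partial$ and $(p,q)$-forms with $p+q\neq n$.
\end{enumerate}
\end{teo}

The statement for $k=n$ is immediate, because $L^2$ holomorphic $n$-forms are harmonic; for the other bidegrees of total degree $n$ see \cite{Oh}. The next theorem shows that the weight in \eqref{hardy} is the correct one. It also shows that no argument based on the growth of a primitive could prove Theorem \ref{main}.

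\begin{teo}\label{sharp}
For $n\geq3$ let $\Omega\subset\C\times\C\times\C^{n-2}$ be the domain
\begin{equation}\label{domain}
\re w+|w|^2+|t|^4+|t|^2\sum_j|z_j|^{2n}+\sum_j|z_j|^{8n}<0 .
\end{equation}
It is bounded and pseudoconvex, with smooth real analytic boundary.
\begin{enumerate}
\item If $d\eta$ is the K\"ahler form of the Bergman metric, or of any K\"ahler metric quasi-isometric to it, then $\sup_{B(R)}|\eta|\geq e^{cR}$ for some $c>0$ and all large $R$. Here $B(R)$ is the Bergman ball about a fixed point.
\item For every large $\Lambda$ there is a smooth compactly supported $3$-form $u$ with
$$\|u\|=1,\qquad \E(u)\leq C/\Lambda,\qquad \ell\leq C\Lambda\ \text{ on }\supp u .$$
\item If $n\geq4$, then \eqref{hardy} fails when $\ell$ is replaced by $\phi(\ell)$, for any positive non-decreasing $\phi$ with $\phi(x)=o(x)$. Moreover the unreduced group $H^{2n-3}_2(\Omega)$ is infinite dimensional, although $\overline H^{2n-3}_2(\Omega)=0$.
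\end{enumerate}
\end{teo}

Some assumption on the boundary is necessary in Theorem \ref{main}. Without one the Bergman metric can be incomplete, and then no choice of closed extension restores the vanishing.

\begin{teo}\label{rough}
For $n\geq3$ the domain
$$\Omega_*=\Big\{x\in\C^n:\ \sum_{j=0}^{n-1}|x_j|^{2n+2}<|x_0|^{2n}\Big\}$$
is bounded and pseudoconvex, and its Bergman metric satisfies $\overline H^{2j}_{2,m\to M}(\Omega_*)\neq0$ for $1\leq j\leq n-1$.
\end{teo}

Theorem \ref{main} is an application of the following general inequality, in which only the size of the potential appears.

\begin{teo}\label{general}
There are constants $\eps_n,C_n>0$ with the following property. Let $(M,\omega)$ be a complete K\"ahler manifold of complex dimension $n$ with $\omega=i\partial\bar\partial\psi$. Let $\varrho$ be a positive $\eps_n$-Lipschitz function such that $|\psi|\leq\varrho^2$. Then
$$\|u/\varrho\|^2\leq C_n\,\E(u)$$
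for every $k$-form $u\in\mathcal D(d)\cap\mathcal D(d^*)$ with $k\neq n$.
\end{teo}

Its proof moves both derivatives off the potential, as in the Chern--Levine--Nirenberg inequalities \cite{CLN}. The second derivatives which then fall on the form are controlled by finite propagation speed, as in \cite{CGT}. To apply it to the Bergman metric we use B{\l}ocki's estimates \cite{Bl} for the pluricomplex Green function, which refine work of Diederich--Ohsawa \cite{DO} and Herbort \cite{He2}. The domain \eqref{domain} is a variant of Herbort's monomial domains \cite{He1}, whose Bergman kernels have logarithmic factors in their growth.

\medskip
\noindent The paper is organized as follows. Section 1 contains two lemmas on Hilbert complexes and a quantitative use of the duality pairing of \cite{Be}. Section 2 proves Theorem \ref{general}, and Section 3 proves Theorem \ref{main}. Section 4 is devoted to Theorems \ref{rough} and \ref{sharp}, and Section 5 lists the cases left open. Forms are complex valued. The letters $c,C$ denote positive constants which may change from line to line.

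\section{Hilbert complexes}

\subsection{Spectral cut-offs}

Let $(H_k,D_k)$ be a Hilbert complex with Laplacians $\Delta_k$; see \cite{BL}. We have $\|\Delta_k^{1/2}u\|^2=\|D_ku\|^2+\|D_{k-1}^*u\|^2$, and the weak Kodaira decomposition
\begin{equation}\label{kodaira}
H_k=\ker\Delta_k\oplus\overline{\ran D_{k-1}}\oplus\overline{\ran D_k^*}
\end{equation}
reduces $\Delta_k$. The Laplacian is bounded below by a positive constant on the second summand if and only if $D_{k-1}$ has closed range. The same holds for the third summand and $D_k$.

Fix an even real Schwartz function $f$ with $f(0)=1$ whose Fourier transform is supported in $[-1,1]$. For $T>0$ put $S_T=f(T\Delta^{1/2})$. The spectral theorem gives, with $C$ depending only on $f$,
\begin{equation}\label{spectral}
\begin{gathered}
\|u-S_Tu\|\leq CT\|\Delta^{1/2}u\|,\qquad
\|\Delta^{1/2}S_Tu\|\leq CT^{-1}\|u\|,\\
\|\Delta S_Tu\|\leq CT^{-1}\|\Delta^{1/2}u\| .
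\end{gathered}
\end{equation}

\begin{lemma}\label{pairing}
If $u\in\mathcal D(D_k)$ and $v\in\mathcal D(D_{k-1}^*)$, then
$$|\langle u-S_Tu,v\rangle|\leq CT\big(\|D_ku\|\,\|v\|+\|u\|\,\|D_{k-1}^*v\|\big).$$
\end{lemma}

\begin{proof}
Write $u=u_0+u_1+u_2$ and $v=v_0+v_1+v_2$ according to \eqref{kodaira}. The self-adjoint operator $1-S_T$ preserves the summands and vanishes on the first. Hence
$$\langle u-S_Tu,v\rangle=\langle u_1,(1-S_T)v_1\rangle+\langle(1-S_T)u_2,v_2\rangle .$$
Now $\|\Delta^{1/2}v_1\|=\|D_{k-1}^*v\|$ and $\|\Delta^{1/2}u_2\|=\|D_ku\|$, so \eqref{spectral} gives the claim.
\end{proof}

The next lemma is the usual duality argument of $L^2$ theory.

\begin{lemma}\label{solve}
Let $A$ be a bounded injective self-adjoint operator on $H_k$ such that $\|Au\|\leq\|\Delta_k^{1/2}u\|$ on $\mathcal D(\Delta_k^{1/2})$. Then $\ker\Delta_k=0$. Moreover, if $v=Ah$ lies in $\ker D_k$, then $v=D_{k-1}u$ with $\|u\|\leq\|h\|$.
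\end{lemma}

\begin{proof}
The first assertion is clear. Let $y\in\mathcal D(D_{k-1}^*)$ and let $y'$ be its projection on $\ker D_k$. Then $D_{k-1}^*y'=D_{k-1}^*y$, and
$$|\langle v,y\rangle|=|\langle h,Ay'\rangle|\leq\|h\|\,\|D_{k-1}^*y\| .$$
The Riesz theorem gives $u$.
\end{proof}

\subsection{The duality pairing and the spectrum}

Let $(M,g)$ be an oriented riemannian manifold. By \cite[\S2.3]{Be}, the integral $\int\alpha\wedge\beta$ of forms in $\ker d_{min}$ of complementary degrees descends to a non-degenerate pairing on $\overline H^*_{2,m\to M}(M,g)$. So these groups are detected by compactly supported forms which are almost closed and have a non-zero wedge pairing. Such forms can be transplanted to any manifold containing an approximate copy of their supports. The proposition below says what they produce there.

Suppose that $g$ is complete. Then $d_{min}=d_{max}$, and smooth compactly supported forms are dense in $\mathcal D(d)\cap\mathcal D(d^*)$. The wave equation has unit propagation speed \cite{Ch,CGT}. Therefore, if $u\in L^2$ has compact support, $S_Tu$ is a smooth form supported in the closed $T$-neighbourhood of $\supp u$, which is compact.

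\begin{prop}\label{quasi}
Let $(M,g)$ be complete and let $A\geq1$, $T>0$. Let $\alpha,\beta$ be smooth compactly supported forms of complementary degrees such that
$$\Big|\int\alpha\wedge\beta\Big|\geq1,\qquad\|\alpha\|,\|\beta\|\leq A,\qquad\|d\alpha\|,\|d\beta\|\leq A/T .$$
Then there is a smooth form $u$ of the same degree as $\alpha$, supported within distance $T$ of $\supp\alpha$, with $\|u\|=1$ and $\E(u)\leq C_AT^{-2}$.
\end{prop}

\begin{proof}
Let $v=\pm*\bar\beta$, with the sign for which $\langle\alpha,v\rangle=\int\alpha\wedge\beta$. Then $\|d^*v\|=\|d\beta\|$. Put $T'=cT/A^2$, with $c\leq1$ so small that Lemma \ref{pairing} gives $|\langle\alpha-S_{T'}\alpha,v\rangle|\leq1/2$. Then $\|S_{T'}\alpha\|\geq1/(2A)$, while $\E(S_{T'}\alpha)\leq C(A/T')^2$ by \eqref{spectral}. Take $u=S_{T'}\alpha/\|S_{T'}\alpha\|$.
\end{proof}

\section{K\"ahler metrics with a potential}

In this section $\omega=i\partial\bar\partial\psi$ is a K\"ahler form on a manifold of complex dimension $n$. All constants depend only on $n$.

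\begin{prop}\label{second}
Let $v$ be a smooth compactly supported $k$-form, $k\neq n$, and suppose that $|\psi|\leq S$ on $\supp v$. Then $\|v\|\leq CS\|\Delta v\|$.
\end{prop}

\begin{proof}
The decomposition into types and the Lefschetz decomposition are pointwise and orthogonal, and they commute with $\Delta$. The primitive components of $v$ have degree at most $\min(k,2n-k)<n$. We may therefore assume that $v$ is primitive, of pure type and of degree $j<n$.

For such a form, $|v|^2dV$ is a constant multiple of $v\wedge\bar v\wedge\omega^{n-j}$. We replace one factor $\omega$ by $i\partial\bar\partial\psi$ and integrate by parts twice:
$$\int v\wedge\bar v\wedge\omega^{n-j}=\int\psi\;i\partial\bar\partial(v\wedge\bar v)\wedge\omega^{n-j-1}.$$
It follows that
$$\|v\|^2\leq CS\big(\|\partial v\|^2+\|\bar\partial v\|^2+\|v\|\,\|\partial\bar\partial v\|\big).$$
The K\"ahler identity $\Delta=2\Delta_\partial=2\Delta_{\bar\partial}$ gives $\|\partial v\|^2+\|\bar\partial v\|^2\leq\langle\Delta v,v\rangle$. It also gives
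$$\|\partial\bar\partial v\|^2\leq\tfrac12\langle\bar\partial\Delta v,\bar\partial v\rangle\leq\tfrac14\|\Delta v\|^2 .$$
Thus $\|v\|^2\leq CS\|v\|\,\|\Delta v\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We take $\eps_n\leq1$. Suppose first that $u$ has compact support in $\{\varrho\leq R\}$. Then $S_Ru$ is smooth with compact support in $\{\varrho\leq2R\}$, where $|\psi|\leq4R^2$. By Proposition \ref{second} and \eqref{spectral},
\begin{equation}\label{local}
\|u\|\leq\|u-S_Ru\|+CR^2\|\Delta S_Ru\|\leq CR\,\E(u)^{1/2}.
\end{equation}

Choose a smooth real function $\chi$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\chi(x-j)^2=1$, and put $\chi_j=\chi(\log_2\varrho-j)$. Then $2^{j-1}\leq\varrho\leq2^{j+1}$ on $\supp\chi_j$, and $\sum_j|d\chi_j|^2\leq C\eps_n^2\varrho^{-2}$ almost everywhere. For a smooth compactly supported $u$ we apply \eqref{local} to each $\chi_ju$ and obtain
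$$\|u/\varrho\|^2\leq\sum_j4^{1-j}\|\chi_ju\|^2\leq C\sum_j\E(\chi_ju)\leq C\,\E(u)+C\eps_n^2\|u/\varrho\|^2 .$$
For $\eps_n$ small the last term is absorbed on the left. The general case follows by density and Fatou's lemma.
\end{proof}

\begin{cor}\label{subquadratic}
If $\omega$ is complete and $|\psi|=o(\dist(x_0,\cdot)^2)$ at infinity, then there are no non-zero $L^2$ harmonic forms of degree $k\neq n$.
\end{cor}

\begin{proof}
Take $\varrho=B+\eps_n\dist(x_0,\cdot)$ with $B$ large.
\end{proof}

\section{Applications to the Bergman metric}

\subsection{A reminder on the Bergman metric}

Let $\Omega$ be a complex manifold, and let $A^2(\Omega)$ be its Hilbert space of square integrable holomorphic forms of top degree. In a coordinate chart we identify these forms with functions. The Bergman kernel and metric are given by
\begin{equation}\label{extremal}
K(x)=\sup_{\|F\|\leq1}|F(x)|^2,\qquad
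g(X,X)=\frac1{K(x)}\sup_{\|F\|\leq1,\ F(x)=0}|XF|^2 .
\end{equation}
The K\"ahler form is $i\partial\bar\partial\log K$, up to a normalizing constant which plays no role here. The metric is invariant under biholomorphisms, and it is positive definite at $x$ if $A^2(\Omega)$ generates the $1$-jets at $x$. It is unchanged by the removal of a proper analytic subset, because $L^2$ holomorphic forms extend across such a set.

The formulas \eqref{extremal} apply to any Hilbert space of holomorphic functions defined near $x$. They depend only on the image of the unit ball in the space of $1$-jets at $x$. If each of two such images is contained in a bounded multiple of the other, the resulting metrics at $x$ are comparable.

Now let $\Omega\subset\C^n$ be a bounded pseudoconvex domain, and let $G_x$ be its pluricomplex Green function with pole at $x$. We use three known results.
\begin{enumerate}
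\item[(a)] If $\partial\Omega$ is Lipschitz, there are $a>0$ and a plurisubharmonic function $\varphi$ with $c\delta^a\leq-\varphi\leq C\delta^a$. This is due to Diederich--Forn{\ae}ss \cite{DiF} for $C^2$ boundaries and to Harrington \cite{Ha} in general.
\item[(b)] If such a function exists then, for $x$ near $\partial\Omega$, the set $\{G_x<-1\}$ is contained in
$$\big\{\,c\,\delta(x)|\log\delta(x)|^{-1/a}\leq\delta\leq C\,\delta(x)|\log\delta(x)|^{n/a}\,\big\}$$
(B{\l}ocki \cite{Bl}).
\item[(c)] There is $c_0>0$ such that the Bergman distance between $x$ and $y$ exceeds $c_0$ whenever $\{G_x<-1\}$ and $\{G_y<-1\}$ are disjoint (B{\l}ocki \cite{Bl}).
\end{enumerate}
For $x$ in a compact set, the sets $\{G_x<-1\}$ stay in a compact set, since $\Omega$ is hyperconvex by (a). So (b) gives $|\ell-\ell(x)|\leq C\log\ell(x)$ on $\{G_x<-1\}$ for all $x$. Together with (c), this yields
\begin{equation}\label{coarse}
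\dist(x,y)\leq c_0\ \Longrightarrow\ |\ell(x)-\ell(y)|\leq C\log\max(\ell(x),\ell(y)).
\end{equation}
Subdividing curves, we deduce
\begin{equation}\label{sqrt}
\big|\sqrt{\ell(x)}-\sqrt{\ell(y)}\big|\leq C(1+\dist(x,y)).
\end{equation}
In particular the Bergman metric is complete.

\subsection{The vanishing theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Comparison with the constant function and with an inscribed ball gives $c\leq K\leq C\delta^{-2n}$. Hence the potential $\psi=\log K$ satisfies $|\psi|\leq C_0\ell$.

Put $\varrho_0=\sqrt{C_0\ell+B}$. If $\dist(x,y)\leq c_0$ and $L=\max(\ell(x),\ell(y))$, then \eqref{coarse} gives
$$|\varrho_0(x)-\varrho_0(y)|\leq\frac{C\log L}{\sqrt{C_0L+B}} .$$
Choose $B$ so large that the right hand side is at most $\eps_nc_0$ for all $L\geq2$. Subdividing curves again, we get $|\varrho_0(x)-\varrho_0(y)|\leq\eps_n(\dist(x,y)+c_0)$ for all $x,y$. The function
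$$\varrho(x)=\sup_y\big(\varrho_0(y)-\eps_n\dist(x,y)\big)$$
is therefore $\eps_n$-Lipschitz, and $\varrho_0\leq\varrho\leq\varrho_0+\eps_nc_0$. Thus $|\psi|\leq\varrho^2\leq C\ell$, and \eqref{hardy} follows from Theorem \ref{general}.

The consequences for $k\neq n$ follow from Lemma \ref{solve}, with $A$ equal to multiplication by $c\,\ell^{-1/2}$. The lemma also applies to the Dolbeault complexes, because $\Delta=2\Delta_{\bar\partial}$ as self-adjoint operators on a complete K\"ahler manifold. In degree $n$, the space $A^2(\Omega)$ is infinite dimensional and consists of harmonic forms.
\end{proof}

For the vanishing of harmonic forms less regularity is needed.

\begin{cor}
Let $\Omega\subset\C^n$ be a bounded domain which admits a continuous negative plurisubharmonic function $\varphi$ with $-\varphi\leq C\delta^a$ for some $a>0$. Then its Bergman metric has no non-zero $L^2$ harmonic forms of degree $k\neq n$.
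\end{cor}

\begin{proof}
For these domains Chen \cite{Chen} proved that $\dist(x_0,\cdot)\geq c\,\ell/\log\ell$ near $\partial\Omega$. So the metric is complete and $|\log K|\leq C\ell=o(\dist(x_0,\cdot)^2)$. Corollary \ref{subquadratic} applies.
\end{proof}

\section{Examples}

\subsection{A domain whose Bergman metric is incomplete}

Let $m\geq1$ and $e=m+2$. Let $Y$ be the total space of the line bundle $\mathcal O(-e)$ over $\mathbb P^m$, and let $E$ be its zero section. We use the standard chart $(t,z)\in\C\times\C^m$, where $t$ is the fibre coordinate. Its complement is a smooth divisor $Z$. For each $i$ there is another chart
\begin{equation}\label{chart}
\sigma=1/z_i,\qquad t'=tz_i^e,\qquad z'_l=z_l/z_i\quad(l\neq i),
\end{equation}
in which $Z=\{\sigma=0\}$. In this chart
\begin{equation}\label{monomial}
t^jz^\nu\,dt\wedge dz=\pm\,(t')^j\,\sigma^{ej+1-|\nu|}\prod_{l\neq i}(z'_l)^{\nu_l}\;dt'\wedge d\sigma\wedge dz' .
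\end{equation}
Take $j\in\{0,1\}$.
\begin{itemize}
\item The forms \eqref{monomial} with $|\nu|\leq ej+1$ are holomorphic on $Y$. Up to sign, their coefficients include $1,t,z_l$ in the first chart and $1,\sigma,t',z_l'$ in the chart \eqref{chart}. So they generate the $1$-jets at every point.
\item The forms with $|\nu|=ej+2$ have a simple pole along $Z$. Up to sign, their coefficients include $1/\sigma$, $t'/\sigma$ and $z'_l/\sigma$.
\end{itemize}
Every neighbourhood of $E$ contains the compact support of a closed $2$-form $\tau$ which is Poincar\'e dual to $E$. It satisfies
\begin{equation}\label{thom}
\int_Y\tau^{m+1}=\int_E\tau^m=(-e)^m .
\end{equation}

\begin{proof}[Proof of Theorem \ref{rough}]
Take $m=n-1$, so that $e=n+1$. The inequality $|t|^2(1+\sum|z_j|^{2e})<1$ defines a relatively compact neighbourhood $F_*$ of $E$ in $Y$. The substitution $x_0=t$, $x_j=tz_j$ identifies $F_*\setminus(E\cup Z)$ with $\Omega_*$. This domain lies in the unit polydisc. It is pseudoconvex, being a sublevel set of a plurisubharmonic function on $\C^*\times\C^{n-1}$.

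Since $A^2(F_*)$ generates the $1$-jets everywhere, the Bergman metric of $\Omega_*$ extends to a smooth K\"ahler metric on $F_*$. Choose $\tau$ with compact support in $F_*$. The set $E\cup Z$ is a union of submanifolds of real codimension two. Hence there are logarithmic cut-off functions which vanish near it, converge boundedly to $1$ off it, and whose differentials tend to zero in $L^2(\supp\tau)$.

It follows that $\tau^j\in\ker d_{min}$ on $\Omega_*$ for $j\geq1$. By \eqref{thom}, $\tau^j$ and $\tau^{n-j}$ have a non-zero pairing for $1\leq j\leq n-1$. Their classes in $\overline H^*_{2,m\to M}$ are therefore non-zero.
\end{proof}

\subsection{The scaling limit of a real analytic domain}

From now on $\Omega$ is the domain \eqref{domain}, and $Y$ is as above with $m=n-2$ and $e=n$. Put
$$P=|t|^4+|t|^2\sum_j|z_j|^{2n},\qquad Q=\sum_j|z_j|^{8n}.$$
The defining function of $\Omega$ is $\rho=|w+\frac12|^2+P+Q-\frac14$. It is plurisubharmonic and proper. Its radial derivative from the point $(-\frac12,0,0)$ is positive on $\{\rho=0\}$. So $\Omega$ is bounded and pseudoconvex, with smooth real analytic boundary.

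Consider the dilations
$$\theta_\lambda(w,t,z)=(\lambda w,\ \lambda^{1/4}t,\ \lambda^{1/(4n)}z),\qquad\lambda>0 .$$
They extend to $\C\times Y$, and they satisfy $P\circ\theta_\lambda=\lambda P$ and $Q\circ\theta_\lambda=\lambda^2Q$. Thus $\Omega$ is biholomorphic to
$$\Omega_\eps=\theta_\eps^{-1}\Omega=\{\re w+P+\eps(|w|^2+Q)<0\}.$$
In the chart \eqref{chart},
$$P=|t'|^4|\sigma|^{4n}+|t'|^2\Big(1+\sum_{l\neq i}|z_l'|^{2n}\Big).$$
So $P$ is a smooth proper function on $Y$ which vanishes exactly on $E$. As $\eps\to0$, the domains $\Omega_\eps$ increase to $W\setminus(\C\times Z)$, where
$$W=\{(w,y)\in\C\times Y:\ \re w+P(y)<0\}.$$

Let $G$ be the group of maps $\gamma=\theta_\lambda+(ib,0)$, with $\lambda>0$ and $b\in\mathbb R$. It preserves $W$, and it acts simply transitively on the half plane $\{\re w<0\}$. We identify $G$ with this half plane by $\gamma\mapsto-\lambda+ib$, and we give it the hyperbolic metric of curvature $-1$. With $F=\{P<1\}\subset Y$, the map
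$$G\times F\to W,\qquad(\gamma,y)\mapsto\gamma(-1,y),$$
is a diffeomorphism. Through it we regard the following two objects as $G$-invariant objects on $W$:
\begin{itemize}
\item the product $h$ of the hyperbolic metric and a fixed riemannian metric on $Y$;
\item the function $s=(1+|z|^2)^{-1/2}$ on $F$, which near $Z$ is a smooth positive multiple of $|\sigma|$.
\end{itemize}
Fix a compact neighbourhood $N\subset F$ of $E$, and put $\kappa=1/(10n)$. For small $\eps$ let
$$\Lambda=\log(1/\eps),\qquad\mu=1+\frac{\Lambda^{-1}}{(\Lambda^{-1}+s^2)^2},$$
$$U_\eps=\{(\gamma,y)\in G\times N:\ \dist(\gamma,1)\leq\log\Lambda+1,\ s(y)\geq\eps^{\kappa/4}\}.$$
We have $\mu\leq1+\Lambda$ and $s^2\mu\leq2$. Since $Z$ has real codimension two, we also have
\begin{equation}\label{integrals}
\int_N\mu\leq C,\qquad\int_{N\cap\{s\geq\eps^{\kappa/4}\}}s^{-2}\leq C\Lambda ,
\end{equation}
where the integrals are taken with respect to the fixed metric on $Y$.

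\begin{prop}\label{metric}
For small $\eps$ we have $U_\eps\subset\Omega_\eps$, and $\ell\leq C\Lambda$ on $\theta_\eps(U_\eps)$. On $U_\eps$ the Bergman metric $g$ of $\Omega_\eps$ satisfies
$$c\,h\leq g\leq C\mu h,\qquad dV_g\leq C\mu\,dV_h,\qquad|ds|_g^2\leq C/\mu .$$
The constants are independent of $\eps$.
\end{prop}

\begin{proof}
Let $(\gamma,y)\in U_\eps$. By invariance it is enough to estimate the Bergman metric of $\Omega'=\gamma^{-1}\Omega_\eps$ at the point $p=(-1,y)$.

\emph{Step 1: the position of $\Omega'$.} The bound on $\dist(\gamma,1)$ gives $\lambda,\lambda^{-1},|b|\leq C\Lambda$. The domain $\Omega'$ is defined by
$$\frac{\rho\circ\theta_\eps\circ\gamma}{\eps\lambda}=\re w+P+\eps\lambda^{-1}|\lambda w+ib|^2+\eps\lambda Q<0 .$$
Fix a compact set $N_1\subset W$ containing $\{-1\}\times N$ in its interior. On $N_1\cap\{|z|\leq\eps^{-\kappa}\}$ the first two terms have sum at most $-c$, while the last two are $O(\eps\Lambda^3)$ and $O(\eps^{1/5}\Lambda)$. On the other hand, the boundedness of $\Omega$ gives $|z|\leq C(\eps\lambda)^{-1/(4n)}$ on $\Omega'$. So for small $\eps$
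\begin{equation}\label{sandwich}
N_1\cap\{|z|\leq\eps^{-\kappa}\}\ \subset\ \Omega'\ \subset\ W\cap\{|z|\leq\eps^{-1}\}.
\end{equation}
In particular $p\in\Omega'$. Moreover $\rho(\theta_\eps\gamma p)\leq-c\eps/\Lambda$. Since $\rho$ is Lipschitz on $\overline\Omega$, we get $\delta\geq c\eps/\Lambda$ at this point, and hence $\ell\leq C\Lambda$.

\emph{Step 2: some elements of $A^2(\Omega')$.} Consider the forms
\begin{equation}\label{test}
(w-1)^{-q}\,t^jz^\nu\,dw\wedge dt\wedge dz,\qquad q\in\{3,4\},\quad j\in\{0,1\},\quad|\nu|\leq nj+2 .
\end{equation}
On $W$ we have $|t|^2\leq C(1+|w|)(1+|z|)^{-2n}$. We integrate first in $t$ and then in $w$, using \eqref{sandwich}. The squared norm of \eqref{test} on $\Omega'$ is then at most
$$C\int_{z\in\C^{n-2},\ |z|\leq1/\eps}(1+|z|)^{2|\nu|-2n(j+1)} .$$
This is $O(1)$ if $|\nu|\leq nj+1$, and $O(\Lambda)$ if $|\nu|=nj+2$.

\emph{Step 3: points away from $Z$.} Suppose $s(y)\geq s_0$ for a fixed $s_0>0$. Then $\Omega'$ contains a ball of fixed radius about $p$, so the unit ball of $A^2(\Omega')$ has bounded $1$-jets at $p$. Conversely, the forms \eqref{test} with $|\nu|\leq nj+1$ realize every $1$-jet of norm one with bounded $L^2$ norm. Thus $g$ is comparable to $h$ at $p$. As $\mu$ is bounded there, the estimates hold.

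\emph{Step 4: points near $Z$.} Use the chart \eqref{chart} for which $|z_i|$ is largest at $y$. Let $\xi$ denote the coordinates $(w,t',z')$, translated so that $\xi(p)=0$. There is a fixed $r_0>0$ such that, if $s_0$ is small enough, the polydisc $\{|\sigma|<r_0,\ |\xi_l|<r_0\}$ lies in $N_1$ and $|\sigma(p)|\leq r_0/2$. By \eqref{sandwich}, the part of this polydisc where $|\sigma|>r_1=C\eps^\kappa$ lies in $\Omega'$.

We claim that the image of the unit ball of $A^2(\Omega')$ in the $1$-jets at $p$ is uniformly comparable to that of the Hilbert space with orthonormal basis
\begin{equation}\label{basis}
1,\qquad\sigma,\qquad\xi_l,\qquad\Lambda^{-1/2}\sigma^{-1},\qquad\Lambda^{-1/2}\sigma^{-1}\xi_l .
\end{equation}
By \eqref{monomial} and Step 2, each function in \eqref{basis} has the same $1$-jet at $p$ as a combination of the forms \eqref{test} of bounded $L^2$ norm. The two values of $q$ allow us to prescribe the derivative in $w$.

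Conversely, let $\Phi$ be the coefficient of a form of norm at most one. Expand it in a Laurent series on $r_1<|\sigma|<r_0$:
$$\Phi=\Phi_++c_1(\xi)\sigma^{-1}+\sum_{j\geq2}c_j(\xi)\sigma^{-j}.$$
Different powers of $\sigma$ are orthogonal on this region. Hence $\Phi_+$ has bounded $L^2$ norm on the whole polydisc, and
$$\|c_1\|^2\leq C/\Lambda,\qquad\|c_j\|^2\leq Cj\,r_1^{2j-2}\quad(j\geq2).$$
We now use the Cauchy estimates. The $1$-jet of $\Phi_+$ at $p$ is bounded, and the $1$-jet of $c_1$ at $\xi=0$ is $O(\Lambda^{-1/2})$. Since $|\sigma(p)|\geq c\eps^{\kappa/4}$, the last sum has $1$-jet at $p$ of size at most $Cr_1|\sigma(p)|^{-3}\leq C\eps^{\kappa/4}$. So the $1$-jet of $\Phi$ is that of a combination of \eqref{basis} with bounded coefficients. This proves the claim.

The kernel of the space \eqref{basis} is $(1+|\xi|^2)(1+\Lambda^{-1}|\sigma|^{-2})+|\sigma|^2$. At $\xi=0$ its logarithm has no mixed second derivatives, and its complex Hessian in $\xi$ is comparable to $|d\xi|^2$. With $x=|\sigma|^2$, the remaining entry is
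$$\partial_\sigma\partial_{\bar\sigma}\log(\Lambda^{-1}+x+x^2)=\frac{\Lambda^{-1}+4\Lambda^{-1}x+x^2}{(\Lambda^{-1}+x+x^2)^2},$$
which is comparable to $\mu$. By the remark following \eqref{extremal}, $g$ is uniformly comparable at $p$ to
$$|d\xi|^2+\mu\,|d\sigma|^2 .$$
This gives the first two estimates. Finally $s$ is a smooth positive multiple of $|\sigma|$, so $|ds|_g^2\leq C(\mu^{-1}+s^2)\leq C/\mu$.
\end{proof}

\subsection{Optimality of the logarithmic loss}

\begin{proof}[Proof of Theorem \ref{sharp}]
We identify $\Omega_\eps$ with $\Omega$ by the isometry $\theta_\eps$.

(1) Consider the holomorphic disc
$$\Sigma=\{w=-1,\ t=0,\ z_l=0\text{ for }l>1,\ s\geq\eps^{\kappa/4}\}\subset U_\eps .$$
By Proposition \ref{metric} its area is at least $c$, its boundary has length at most $C\sqrt\Lambda\,\eps^{\kappa/4}$, and its diameter is at most $C\sqrt\Lambda$. The same bounds hold for any quasi-isometric metric. Stokes' theorem gives
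$$\sup_{\partial\Sigma}|\eta|\geq c\Lambda^{-1/2}e^{\kappa\Lambda/4}.$$
The centre of $\Sigma$ is the point $(-\eps,0,0)$ of $\Omega$. Proposition \ref{metric}, applied with $\lambda$ in place of $\eps$, shows that the curve $\lambda\mapsto(-\lambda,0,0)$ has speed at most $C/\lambda$ for small $\lambda$. So $\Sigma\subset B(C\Lambda)$, and the assertion follows.

(2) Choose $\tau$ as in \eqref{thom}, supported in $N$. Let $x_1+ix_2$ be a conformal map from $G$ to the unit disc sending $1$ to $0$. The $L^2$ norm of a $1$-form on a surface is conformally invariant, so
\begin{equation}\label{tail}
\int_G|dx_i|^2\leq C,\qquad\int_{\dist(\gamma,1)\geq\log\Lambda}|dx_i|^2\leq C/\Lambda .
\end{equation}
We use two cut-off functions with values in $[0,1]$.
\begin{itemize}
\item The function $\chi_1$ on $G$ equals $1$ on the ball of radius $\log\Lambda$ about $1$. It is supported in the ball of radius $\log\Lambda+1$, and $|d\chi_1|\leq2$.
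\item The function $\chi_2$ on $F$ is $\chi(\log s/\log\eps)$, where $\chi$ is smooth, equals $1$ on $(-\infty,\kappa/8]$ and vanishes on $[\kappa/4,\infty)$.
\end{itemize}
On $W=G\times F$ put
$$\alpha=\chi_1\chi_2\,dx_1\wedge\tau,\qquad\beta=\chi_1\chi_2\,dx_2\wedge\tau^{n-2}.$$
These forms are supported in $U_\eps$, and they have degrees $3$ and $2n-3$. By \eqref{thom} and dominated convergence, $|\int\alpha\wedge\beta|\to\pi n^{n-2}>1$ as $\eps\to0$.

Proposition \ref{metric} gives $|dx_1\wedge\tau|_g\leq C|dx_1|_h$ and $|d\chi_1|_g\leq C$. It also gives $|d\chi_2|_g^2\,dV_g\leq C\Lambda^{-2}s^{-2}dV_h$. Using Fubini's theorem, \eqref{integrals} and \eqref{tail}, we obtain $\|\alpha\|^2\leq C$ and
$$\|d\alpha\|^2\leq\frac C\Lambda\int_N\mu+\frac C{\Lambda^2}\int_{N\cap\{s\geq\eps^{\kappa/4}\}}s^{-2}\leq\frac C\Lambda .$$
The same bounds hold for $\beta$.

We apply Proposition \ref{quasi} with $T=\sqrt\Lambda$. It yields a $3$-form $u$ with $\|u\|=1$ and $\E(u)\leq C/\Lambda$, supported within distance $\sqrt\Lambda$ of $U_\eps$. Since $\ell\leq C\Lambda$ on $U_\eps$, the inequality \eqref{sqrt} gives $\ell\leq C\Lambda$ on $\supp u$, with a larger constant.

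(3) Let $n\geq4$, so that $3\neq n$. If \eqref{hardy} held with $\phi(\ell)$ in place of $\ell$, the forms just constructed would give $1/\phi(C\Lambda)\leq C'/\Lambda$. This is false for large $\Lambda$.

These forms also show that $0$ lies in the spectrum of $\Delta_3$, while $\ker\Delta_3=0$ by Theorem \ref{main}. So $\Delta_3$ has no positive lower bound on at least one of $\overline{\ran d_3^*}$ and $\overline{\ran d_2}$. The Hodge star maps the first of these spaces into $\overline{\ran d_{2n-4}}$. Multiplication by $\omega^{n-3}$ maps the second into the same space. Both maps are bounded, bounded below, and commute with the Laplacian.

Hence $\Delta_{2n-3}$ has no positive lower bound on $\overline{\ran d_{2n-4}}$, and the range of $d_{2n-4}$ is not closed. A closed operator whose range has finite codimension in a closed subspace has closed range. Therefore $H^{2n-3}_2(\Omega)$ is infinite dimensional. The reduced group vanishes by Theorem \ref{main}, because $2n-3>n$.
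\end{proof}

\section{Final considerations}

Theorems \ref{main} and \ref{sharp} show that on weakly pseudoconvex domains the reduced and unreduced theories behave differently, even when the boundary is real analytic. The difference has a concrete source. The Bergman metric of a scaling limit can have a completion containing compact subvarieties which are absent from the domain. Their Thom classes, multiplied by $L^2$ harmonic forms of the hyperbolic plane, belong to the groups $\overline H^k_{2,m\to M}$ of the limit. On the original domain they give almost harmonic forms, and \eqref{hardy} prevents these from being harmonic.

Two questions are not settled here.
\begin{itemize}
\item For $n=2$ and $n=3$, does $d$ have closed range for the Bergman metric of every bounded smooth pseudoconvex domain? When $n=3$, the forms of Theorem \ref{sharp} lie in the middle degree and give no obstruction.
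\item Do the $L^2$ harmonic forms vanish outside the middle degree on every bounded domain whose Bergman metric is complete? The domain of Theorem \ref{rough} does not decide this, since its metric is incomplete.
\end{itemize}

\end{document}
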